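\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\title{On the rank of finite quotients of hyperbolic $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By counting homomorphisms to finite groups, we show that the fundamental group of a hyperbolic $3$-manifold may need more generators than its profinite completion. This answers a question of Agol.

The gap can be large. For every $n$ there is a hyperbolic $3$-manifold of finite volume whose group has rank $2n+1$, while all its finite quotients are generated by $n+4$ elements. Closed manifolds show the same behaviour.
\end{abstract}

\section{Introduction}

We write $d(\Gamma)$ for the rank of a finitely generated group $\Gamma$, that is, the least size of a generating set. The least number $d(\widehat{\Gamma})$ of topological generators of the profinite completion is the largest rank of a finite quotient of $\Gamma$, so it bounds $d(\Gamma)$ from below. Residual finiteness does not make this bound sharp. Noskov \cite{noskov} gave metabelian counterexamples, and in the groups of Wise \cite{wise} the rank is arbitrarily large while $d(\widehat{\Gamma})$ stays bounded. For free products of finite groups of coprime orders, a drop was found by Kov\'{a}cs and Sim \cite{kovsim} for solvable quotients and by Lucchini \cite{luch} for all finite quotients.

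Now let $\Gamma$ be the fundamental group of a hyperbolic $3$-manifold of finite volume. Its rank is a delicate invariant; for instance, Li \cite{li} proved that it can be smaller than the Heegaard genus. In the list of problems closing his ICM address, Agol \cite{agol} asked whether the rank is always attained by a finite quotient, that is, whether
\begin{equation*}
d(\widehat{\Gamma})=d(\Gamma).
\end{equation*}
To our knowledge, no counterexample was known. We show that the finite quotients can miss almost half of the generators. All $3$-manifolds in this paper are orientable.

\begin{theorem}
\label{cusped}For every $n\geq 1$ there is a complete hyperbolic $3$-manifold of finite volume whose fundamental group $\Gamma$ satisfies
\begin{equation*}
d(\Gamma)=2n+1\quad\text{and}\quad n+2\leq d(\widehat{\Gamma})\leq n+4.
\end{equation*}
\end{theorem}

The method comes from Ab\'{e}rt and Heged\H{u}s \cite{ah}. For a nontrivial finite group $H$ they consider the first of the two quantities
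\begin{equation*}
h(\Gamma,H)=\frac{\log |\Hom(\Gamma,H)|}{\log |H|},\qquad h(\Gamma)=\sup_{H}h(\Gamma,H).
\end{equation*}
They observe that $h(\Gamma,H)$ is additive under free products, does not grow under quotients and is at most $d(\widehat{\Gamma})$. Using targets $V^{m}\rtimes R$ with $m\rightarrow\infty$, they deduce that $d(\widehat{\Gamma})\geq n$ for a free product of $n$ nontrivial finite groups. We use their count for an upper bound. This is possible because their estimate is close to sharp for every group.

\begin{proposition}
\label{converse}Let $\Gamma$ be a finitely generated group and let $k\geq 2$ be an integer with $k\geq h(\Gamma)+1/5$. Then $d(\widehat{\Gamma})\leq k$.
\end{proposition}

This is a short consequence of the limit argument of \cite{ah} and the theory of crown-based powers of Dalla Volta and Lucchini \cite{dvl}. The use of that theory for upper bounds on ranks is well established; see \cite{luch} and, for random profinite groups, \cite{ps}. It makes our results depend on the Classification of Finite Simple Groups.

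The manifolds in Theorem \ref{cusped} are glued from $n$ handlebodies of genus two. Each handlebody contributes a dihedral free factor to a quotient of $\Gamma$, and hence adds $2$ to the rank. Our main estimate, Lemma \ref{count}, shows that it adds little more than $1$ to $h(\Gamma,H)$, apart from an error coming from one prime. In the spirit of \cite{kovsim}, we give different primes to different handlebodies.

The same pieces also yield closed manifolds.

\begin{theorem}
\label{closed}There is a constant $c$ such that for every $n\geq 2$ some closed hyperbolic $3$-manifold has a fundamental group $\Gamma$ with
\begin{equation*}
d(\Gamma)\geq 2n\quad\text{and}\quad d(\widehat{\Gamma})\leq n+c.
\end{equation*}
\end{theorem}

If one only wants the two numbers to differ, then surface bundles suffice, and there are closed examples of rank $5$.

\begin{theorem}
\label{fibred}Let $\phi$ be an orientation preserving homeomorphism of the closed orientable surface $\Sigma$ of genus $g\geq 2$ and let $\Gamma$ be the fundamental group of its mapping torus. If there is no prime $p$ such that $\phi$ acts on $H_{1}(\Sigma,\mathbb{F}_{p})$ as a scalar, then $d(\widehat{\Gamma})\leq 2g$. For every $g\geq 2$ there are such $\phi$ for which the mapping torus is hyperbolic and $d(\Gamma)=2g+1$.
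\end{theorem}

\section{Proofs}

We begin with Proposition \ref{converse}. For a finite group $L$ with a given normal subgroup $N$, put
\begin{equation*}
L_{t}=\{(l_{1},\ldots ,l_{t})\in L^{t}\mid l_{1}N=\cdots =l_{t}N\}.
\end{equation*}
If $L=V\rtimes R$ and $N=V$, this is the target $V^{t}\rtimes R$ of \cite{ah}. The first part of the next theorem is \cite[Theorem 1.4]{dvl}. The second combines the main theorems of \cite{lm} and \cite{dl}.

\begin{theorem}[Dalla Volta, Detomi, Lucchini, Menegazzo]
\label{crown}Let $k\geq 2$.\newline
1) Let $G$ be a finite group with $d(G)>k$ whose proper quotients all have rank at most $k$. Then $G\cong L_{t}$ for some $t\geq 1$, where $N$ is the unique minimal normal subgroup of $L$ and is either nonabelian or complemented.\newline
2) Let $L$ be a finite group with a unique minimal normal subgroup $N$. If $N$ is nonabelian and $d(L/N)\leq k$, then at least half of the $k$-tuples that generate $L$ modulo $N$ generate $L$.
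\end{theorem}

We turn this into a counting criterion. As usual, $Z^{1}(\Gamma,V)$ is the group of $1$-cocycles.

\begin{lemma}
\label{criterion}Let $\Gamma$ be finitely generated and let $k\geq 2$ be an integer. Then $d(\widehat{\Gamma})\leq k$, provided that the following two conditions hold.\newline
a) Every finite simple $\Gamma$-module $V$ satisfies $|Z^{1}(\Gamma,V)|\leq |V|^{k}$.\newline
b) If the finite group $L$ has a unique minimal normal subgroup $N$ and $N$ is nonabelian, then each epimorphism $\Gamma\rightarrow L/N$ lifts to at most $|N|^{k}/2$ epimorphisms $\Gamma\rightarrow L$.
\end{lemma}

\noindent\textbf{Proof. }Suppose not, and take a finite quotient of $\Gamma$ of rank greater than $k$ and of least order. It has the form $L_{t}$ as in Theorem \ref{crown}, and $R=L/N$ has rank at most $k$. We get a contradiction by mapping the free group $F_{k}$ onto $L_{t}$.

Let first $N=V$ be abelian. Then $L_{t}=V^{t}\rtimes R$, the $R$-module $V$ is simple and $E=\mathrm{End}_{R}(V)$ is a field. Consider any epimorphism $\Delta\rightarrow R$ from a finitely generated group, with kernel $\Delta_{0}$. Its lifts to $L_{t}$ correspond to $t$-tuples in $Z^{1}(\Delta,V)$. A lift maps $\Delta_{0}$ onto a submodule of $V^{t}$, so it is surjective exactly when the restrictions of the $t$ cocycles to $\Delta_{0}$ are linearly independent over $E$. The cocycles vanishing on $\Delta_{0}$ form $Z^{1}(R,V)$. Thus a surjective lift exists if and only if
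\begin{equation*}
|E|^{t}\,|Z^{1}(R,V)|\leq |Z^{1}(\Delta,V)|.
\end{equation*}
This inequality is true for $\Delta=\Gamma$. Since $|Z^{1}(F_{k},V)|=|V|^{k}$, condition a) makes it true for $\Delta=F_{k}$.

Let now $N$ be nonabelian, and let $C$ be the group of automorphisms of $L$ that induce the identity on $R$. Two surjective lifts to $L$ of an epimorphism onto $R$ have the same kernel exactly when they differ by an element of $C$. So each kernel accounts for $|C|$ lifts. The $t$ coordinate maps $\Gamma\rightarrow L_{t}\rightarrow L$ have different kernels, and b) gives $t|C|\leq |N|^{k}/2$. By Theorem \ref{crown}, some epimorphism $F_{k}\rightarrow R$, with kernel $K$ say, has at least $|N|^{k}/2$ surjective lifts. We can therefore choose $t$ of them with different kernels $K_{1},\ldots ,K_{t}$. These kernels have the same index and $K/K_{i}\cong N$ is a chief factor of $F_{k}$, so $K_{i}K_{j}=K$ for $i\neq j$. As $N$ is perfect, iterated commutators show that $\bigcap_{i\neq j}K_{i}$ maps onto $K/K_{j}$. Hence the chosen lifts together map $K$ onto $N^{t}$ and $F_{k}$ onto $L_{t}$. $\square$

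\bigskip

\noindent\textbf{Proof of Proposition \ref{converse}. }Let $N\neq 1$ be a normal subgroup of a finite group $L$, and suppose that a homomorphism $\Gamma\rightarrow L/N$ has $\ell$ lifts to $L$. Any $m$ lifts define a homomorphism to $L_{m}$, so
\begin{equation*}
\ell^{m}\leq |\Hom(\Gamma,L_{m})|\leq \left(|N|^{m}|L/N|\right)^{h(\Gamma)}.
\end{equation*}
Taking $m$-th roots and letting $m\rightarrow\infty$, we obtain $\ell\leq |N|^{h(\Gamma)}\leq |N|^{k-1/5}$.

For $L=V\rtimes R$, where $R$ is the image of $\Gamma$ in $\Aut(V)$, this gives condition a) of Lemma \ref{criterion}. It also gives b), since there $|N|\geq 60>2^{5}$. $\square$

\bigskip

Next we prepare the estimate behind Theorems \ref{cusped} and \ref{closed}.

\bigskip

Let $\kappa(N)$ be the number of conjugacy classes of a finite group $N$. If $N\vartriangleleft H$ and $b\in H$, then
\begin{equation}
\sum_{y\in bN}|C_{N}(y)|=\sum_{w\in N}|C_{H}(w)\cap bN|\leq\sum_{w\in N}|C_{N}(w)|=|N|\,\kappa(N).
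\label{classes}
\end{equation}

Two known facts about a finite simple group $S$ will be used. By the Lie rank of $S$ we mean the rank of the ambient algebraic group. Liebeck and Pyber \cite{lp} prove that $\kappa(S)\leq (6q)^{r}$ for $S$ of Lie rank $r$ over $\mathbb{F}_{q}$, and that $\kappa(A_{r})\leq 2^{r-1}$. In both families it follows that $\log\kappa(S)/\log|S|\rightarrow 0$ as $r\rightarrow\infty$. The second fact concerns bounded Lie rank.

\begin{lemma}
\label{centralizers}For every $r$ there is a number $z(r)$ such that in a finite simple group of Lie type of Lie rank at most $r$, the centralizers of the elements of prime order fall into at most $z(r)$ conjugacy classes.
\end{lemma}

\noindent\textbf{Proof. }Here bounded means bounded in terms of $r$. The simple group $S$ is a normal subgroup of bounded index in $\mathbf{G}^{\sigma}$, for a simple algebraic group $\mathbf{G}$ of adjoint type and a Steinberg endomorphism $\sigma$. So it is enough to count the groups $C_{\mathbf{G}}(s)$ up to conjugacy under $\mathbf{G}^{\sigma}$. An element $s$ of prime order is unipotent or semisimple. The number of unipotent classes of $\mathbf{G}^{\sigma}$ is bounded \cite{ls}. A semisimple $s$ lies in a $\sigma$-stable maximal torus $\mathbf{T}$, and these tori form a bounded number of $\mathbf{G}^{\sigma}$-classes. Moreover, $C_{\mathbf{G}}(s)$ is generated by $\mathbf{T}$, some root subgroups and some cosets of $\mathbf{T}$ in its normalizer (see \cite[Chapters 14, 25, 26]{mt}). For a given $\mathbf{T}$ this leaves a bounded number of possibilities. $\square$

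\bigskip

For an odd prime $p$ consider the words
\begin{equation*}
u(x,y)=xyx^{-1}y\quad\text{and}\quad v_{p}(x,y)=x^{2}y^{p}.
\end{equation*}
Both vanish on the dihedral group $D_{p}$ of order $2p$ when $x$ is a reflection and $y$ is a rotation. We write $|N|_{p}$ for the largest power of $p$ dividing $|N|$.

\begin{lemma}
\label{count}For every $\varepsilon>0$ the following is true for all sufficiently large primes $p$. Let $H$ be a finite group, let $N\vartriangleleft H$ and let $a,b,g_{1},g_{2}\in H$. Then the set
\begin{equation*}
\Omega=\{(x,y)\in aN\times bN\mid u(x,y)=g_{1},\ v_{p}(x,y)=g_{2}\}
\end{equation*}
has at most $|N|^{1+\varepsilon}|N|_{p}$ elements.
\end{lemma}

\noindent\textbf{Proof. }We use induction on $|N|$, the case $N=1$ being clear. The size of $p$ matters only in Case 5, where the condition on it depends on $\varepsilon$ alone.

We may assume that $(a,b)\in\Omega$ and $H=\langle a,b\rangle N$. Then $H=\langle x,y\rangle N$ for every $(x,y)\in\Omega$. Suppose that $1<N_{0}<N$ with $N_{0}\vartriangleleft H$. Induction applied to $N/N_{0}$ bounds the image of $\Omega$ modulo $N_{0}$, and induction applied to $N_{0}$ bounds each fibre. The product of the two bounds is the required one. So we may assume that $N$ is a minimal normal subgroup of $H$.

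If $(x,y)$ and $(xw,y)$ both lie in $\Omega$, then $w\in N$, and comparing the values of $u$ and of $v_{p}$ gives
\begin{equation}
y^{-1}wy=w\quad\text{and}\quad x^{-1}wx=w^{-1}.
\label{w}
\end{equation}
Call $(x,y)\in\Omega$ \emph{flexible} if some $w\in N\setminus\{1\}$ satisfies (\ref{w}). A pair that is not flexible is determined by $y$, so there are at most $|N|$ such pairs.

\medskip

\emph{Case 1: $N$ is abelian.} We may assume that there is a flexible pair. For its $w$, the subgroup $\langle w\rangle$ is normalized by $x$, $y$ and $N$, so it equals $N$. Hence $y$, and with it the whole coset $bN$, centralizes $N$. Now if $(x',y')$ and $(x',y's)$ lie in $\Omega$, the value of $v_{p}$ shows that $s^{p}=1$. Thus $|\Omega|\leq |N|\,|N|_{p}$.

\medskip

From now on $N=S^{m}$ with $S$ nonabelian simple.

\medskip

\emph{Case 2: $m\geq 1/\varepsilon$.} For $(x,y)\in\Omega$ the group $\langle x,y\rangle$ permutes the $m$ factors transitively. So an element $w$ satisfying (\ref{w}) is determined by its first coordinate. Therefore $|\Omega|\leq |N||S|\leq |N|^{1+\varepsilon}$.

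\medskip

\emph{Case 3: $\kappa(S)\leq |S|^{\varepsilon}$.} By (\ref{w}), each $y$ occurs in at most $|C_{N}(y)|$ pairs. Now (\ref{classes}) gives $|\Omega|\leq |N|\kappa(S)^{m}\leq |N|^{1+\varepsilon}$.

\medskip

By the Classification and the bounds of Liebeck and Pyber, there is an $r=r(\varepsilon)$ such that all but finitely many of the groups $S$ outside Case 3 are of Lie type and of Lie rank at most $r$.

\medskip

\emph{Case 4: $m<1/\varepsilon$, the group $S$ is of Lie type and of Lie rank at most $r$, and $|S|$ is large in terms of $\varepsilon$.} Let $(x,y)$ be flexible. Passing to a power, we can take $w$ of prime order. By (\ref{w}), both $x$ and $y$ normalize $C=C_{N}(w)$. The group $C$ is the product of the centralizers of the coordinates of $w$. By Lemma \ref{centralizers}, the subgroups $C$ arising in this way lie in at most $(z(r)+1)^{1/\varepsilon}$ conjugacy classes of subgroups of $N$.

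Fix one such class and let $j$ be its size. For $C$ in the class we have $1<C<N$, so $C$ is not normal in $H$. Some member of the class is normalized by a pair in $\Omega$, and $H=\langle x,y\rangle N$, so $j>1$. Thus $N$ acts nontrivially on $j$ points, which forces $j!\geq |S|$. For each $C$ in the class, apply induction to the group $N_{H}(C)$ and its normal subgroup $N\cap N_{H}(C)$, of order $|N|/j$. It shows that at most $(|N|/j)^{1+\varepsilon}|N|_{p}$ pairs in $\Omega$ normalize $C$. The whole class therefore accounts for at most $j^{-\varepsilon}|N|^{1+\varepsilon}|N|_{p}$ pairs.

Let $j_{0}$ be the least integer with $j_{0}!\geq |S|$. Summing over the classes and adding the pairs that are not flexible, we get
\begin{equation*}
|\Omega|\leq\left(|N|^{-\varepsilon}+(z(r)+1)^{1/\varepsilon}j_{0}^{-\varepsilon}\right)|N|^{1+\varepsilon}|N|_{p}.
\end{equation*}
The first factor is less than $1$ once $|S|$ is large in terms of $\varepsilon$.

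\medskip

\emph{Case 5: the remaining groups $N$.} Up to isomorphism these form a finite list that depends only on $\varepsilon$. Take $p$ larger than $|\Aut(N)|$ for every $N$ on the list. If $(x,y)$ and $(x,y')$ lie in $\Omega$, then $y^{p}=y'^{p}$. Taking $p$-th powers is injective on $\Aut(N)$, so $y$ and $y'$ induce the same automorphism of $N$. Hence $y^{-1}y'\in Z(N)=1$, and $|\Omega|\leq |N|$. $\square$

\bigskip

We now realize the two words on the boundary of a handlebody.

\begin{lemma}
\label{block}Let $p$ be an odd prime and let $B$ be a handlebody of genus two. There are a basis $x,y$ of $\pi_{1}B$ and a decomposition $\partial B=P\cup A\cup P'$ into two pairs of pants $P,P'$ and a union $A$ of three annuli, each joining $P$ to $P'$, with the following properties.\newline
1) Both $\pi_{1}P$ and $\pi_{1}P'$ embed in $\pi_{1}B$. The first has image $\langle u,v_{p}\rangle$, and the second lies in the normal closure of $u$ and $v_{p}$.\newline
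2) The manifold $B\setminus A$ has a complete hyperbolic metric of finite volume whose boundary consists of two totally geodesic thrice-punctured spheres.
\end{lemma}

\noindent\textbf{Proof. }Form a Klein bottle from a square with boundary word $xyx^{-1}y$ and remove an open disc from the middle of the square. The orientable interval bundle over this surface is a handlebody $B$ of genus two, and $x,y$ is a basis of $\pi_{1}B$. The boundary of $B$ contains the orientation double cover of the surface. This is a torus with two holes, made of two copies of the holed square.

Take a lift $o$ of the vertex as base point. The loops $y$ and $x^{2}$ lift to simple loops $\tilde{y}$ and $\tilde{x}$ that cross once, at $o$. The two lifts of the circle $y$ cut the double cover into two holed cylinders, each being one of the squares with its $x$-sides glued. The loop $\tilde{x}$ runs from $o$ through the first cylinder and returns through the second.

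Let $\alpha$ be the boundary of the hole in the first square. Join $o$ to $\alpha$ by an arc $\delta$ inside that square, starting at the corner from which the boundary reads $xyx^{-1}y$. The resulting based loop represents $u$. Next take a circle in the second cylinder, parallel and close to $\tilde{y}$. It misses $\alpha\cup\delta$ and crosses $\tilde{x}$ once, just before $\tilde{x}$ returns to $o$. Applying $p$ Dehn twists along this circle in the suitable direction turns $\tilde{x}$ into a simple loop $\beta$ that represents $x^{2}y^{p}$ and meets $\alpha\cup\delta$ only at $o$.

Let $P$ be a regular neighbourhood of $\alpha\cup\delta\cup\beta$ in $\partial B$. It is a pair of pants, and $\pi_{1}P$ has image $\langle u,v_{p}\rangle$. In $H_{1}(B)=\mathbb{Z}^{2}$ its three boundary curves have, up to sign, the classes
\begin{equation*}
(0,2),\qquad (2,p),\qquad (2,p\pm 2).
\end{equation*}
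These are pairwise linearly independent. So $\alpha\cup\beta$ does not separate $\partial B$, and its complement is a sphere with four holes, two of which are joined by $\delta$. The complement of $P$ is therefore again a pair of pants. We split it into a collar $A$ of $\partial P$ and the rest $P'$. The image of $\pi_{1}P'$ is generated by a conjugate of $u$ and a conjugate of $v_{p}$. By homology neither pants group has cyclic image. So both images are free of rank two and both maps are injective. This proves 1).

The last two classes above are primitive, and the cyclically reduced word $u$ is not a proper power. So the cores of the annuli generate pairwise nonconjugate maximal cyclic subgroups of the free group $\pi_{1}B$. This says that $(B,A)$ is a pared manifold. By Thurston's hyperbolization theorem for pared manifolds \cite{morgan}, the interior of $B$ has a geometrically finite hyperbolic structure with parabolic locus $A$. Its convex core is three-dimensional: otherwise $\pi_{1}P$ would have index at most $2$ in $\pi_{1}B$, whereas it lies in the kernel of $\pi_{1}B\rightarrow D_{p}$. Hence the convex core is homeomorphic to $B\setminus A$ and has finite volume. Its boundary components are thrice-punctured spheres, so they are totally geodesic (see \cite{kms}). $\square$

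\bigskip

\noindent\textbf{Proof of Theorem \ref{cusped}. }Put $\varepsilon=1/(2n)$ and choose different odd primes $p_{1},\ldots ,p_{n}$ for which Lemma \ref{count} holds. Let $B_{i}$, with $A_{i}$, $P_{i}$, $P_{i}'$ and $x_{i},y_{i}$, be given by Lemma \ref{block} for $p_{i}$. Glue $P_{i}'$ to $P_{i+1}$ for $1\leq i<n$ by orientation reversing homeomorphisms and call the result $Y$. Gluing also $P_{n}'$ to $P_{1}$ gives a manifold $M$. Its boundary consists of tori, assembled from the annuli. Let $\Lambda=\pi_{1}Y$ and $\Gamma=\pi_{1}M$.

Every homeomorphism between hyperbolic thrice-punctured spheres is isotopic to an isometry. So the metrics of Lemma \ref{block} combine to a hyperbolic metric of finite volume on the interior of $M$. A cross-section of a cusp of $B_{i}\setminus A_{i}$ is a flat annulus with two geodesic boundary circles of equal length. If we choose the same small length throughout, these annuli close up to flat tori. Hence the metric is complete.

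The group $\Lambda$ is an iterated amalgam of the groups $\pi_{1}B_{i}=\langle x_{i},y_{i}\rangle$ along the pants groups. Choosing the connecting paths one after another, we can arrange that
\begin{equation}
u(x_{i},y_{i}),\ v_{p_{i}}(x_{i},y_{i})\in\langle x_{i-1},y_{i-1}\rangle\qquad (2\leq i\leq n).
\label{chain}
\end{equation}
The group $\Gamma$ is an HNN extension of $\Lambda$, so $d(\Gamma)\leq 2n+1$. The epimorphism $\pi_{1}B_{i}\rightarrow D_{p_{i}}$ kills both pants groups of $B_{i}$. So with $D=D_{p_{1}}\ast\cdots\ast D_{p_{n}}$ we obtain epimorphisms
\begin{equation*}
\Lambda\rightarrow D\quad\text{and}\quad\Gamma\rightarrow D\ast\mathbb{Z}.
\end{equation*}
By Grushko's theorem the rank is additive under free products. Thus $d(\Lambda)=2n$ and $d(\Gamma)=2n+1$.

Now let $H$ be a nontrivial finite group. We construct a homomorphism $\Lambda\rightarrow H$ one handlebody at a time. There are $|H|^{2}$ choices for the images of $x_{1},y_{1}$. By (\ref{chain}), the images of $x_{i-1},y_{i-1}$ prescribe the values of $u$ and $v_{p_{i}}$ on the images of $x_{i},y_{i}$. Lemma \ref{count} with $N=H$ then gives
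\begin{equation*}
|\Hom(\Lambda,H)|\leq |H|^{2}\prod_{i=2}^{n}|H|^{1+\varepsilon}|H|_{p_{i}}\leq |H|^{3+(n-1)(1+\varepsilon)},
\end{equation*}
where the last step uses that the primes are different. Consequently
\begin{equation}
h(\Lambda)\leq n+\frac{5}{2}.
\label{hlambda}
\end{equation}
Since $\Gamma$ is a quotient of $\Lambda\ast\mathbb{Z}$, we have $h(\Gamma)\leq h(\Lambda)+1\leq n+7/2$. Proposition \ref{converse} yields $d(\widehat{\Gamma})\leq n+4$.

For the lower bound, consider $G=\mathbb{F}_{p_{1}}^{\,n+1}\rtimes\{\pm 1\}$. It is generated by $n+2$ point reflections, any two of which generate a copy of $D_{p_{1}}$. Map the factor $D_{p_{1}}$ of $D\ast\mathbb{Z}$ onto the group generated by the first two, and map the other $n$ factors onto the groups of order $2$ generated by the remaining ones. This makes $G$ a quotient of $\Gamma$. Nielsen moves turn any generating set of $G$ into one reflection together with translations, and the translations must span $\mathbb{F}_{p_{1}}^{\,n+1}$. So $d(\widehat{\Gamma})\geq d(G)=n+2$. $\square$

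\bigskip

To get closed manifolds we cap off $Y$ instead of joining its two ends. The device of surgery on a null-homotopic hyperbolic knot is taken from Boileau and Wang \cite{bw}. It relies on the following case of the main result of \cite{myers}.

\begin{theorem}[Myers]
\label{myers}Every knot in a handlebody of genus two is homotopic to a knot whose exterior is irreducible, has incompressible boundary, and contains no properly embedded incompressible annuli or tori other than boundary parallel ones.
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{closed}. }Fix a handlebody $B_{0}$ of genus two and a null-homotopic knot $K\subset B_{0}$ whose exterior $Z$ is as in Theorem \ref{myers}. Put $c=d(\pi_{1}Z)+3$. These choices do not depend on $n$.

Let $Y$, $M$, $\Lambda$ and $D$ be as in the previous proof. The manifold $Y$ is irreducible, since it is glued from handlebodies along incompressible surfaces. Its boundary has genus two and consists of $P_{1}$, $P_{n}'$ and three annuli.

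We claim that $\Lambda$ contains no $\mathbb{Z}^{2}$. Such a subgroup of $\pi_{1}M$ has finite index in a conjugate of the group of a boundary torus. Every boundary torus winds around the cycle $B_{1},\ldots ,B_{n}$, so its group has infinite image under the map $\pi_{1}M\rightarrow\mathbb{Z}$ given by the HNN extension. This map kills $\Lambda$, and the claim follows.

Next, $\partial Y$ is incompressible. Otherwise, cutting along a compressing disc leaves one or two irreducible manifolds, each bounded by a torus. By the claim these tori are compressible, so the pieces are solid tori. Then $Y$ is a handlebody of genus two, contrary to $d(\Lambda)=2n\geq 4$.

The two boundary curves of $P_{1}$ that represent $u$ and $v_{p_{1}}$ together do not separate $\partial Y$. Glue $B_{0}$ to $Y$ so that both bound discs in $B_{0}$, and call the resulting closed manifold $W$. The epimorphism $\Lambda\rightarrow D$ kills these curves, so it factors through $\pi_{1}W$.

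Let $X=Y\cup Z$ be the exterior of $K$ in $W$. It is glued from irreducible pieces along an incompressible surface, so it is irreducible with incompressible boundary. Isotope an incompressible torus in $X$ to meet $\partial Y$ minimally. If the intersection were nonempty, the torus would meet $Z$ in incompressible annuli. These are boundary parallel, so the intersection could be reduced. The torus cannot lie in $Y$ by the claim, so it lies in $Z$ and is parallel to $\partial X$. Also, $X$ is not Seifert fibred, because it has nonempty boundary and contains a closed incompressible surface of genus two. By Thurston's hyperbolization and Dehn filling theorems \cite{thurston}, the interior of $X$ is hyperbolic of finite volume, and so are all but finitely many of its Dehn fillings. Let $\Gamma$ now be the group of one such closed hyperbolic filling.

Since $K$ is null-homotopic, the epimorphism $\pi_{1}X\rightarrow\pi_{1}W$ kills $\pi_{1}\partial X$ and hence factors through $\Gamma$. Therefore $d(\Gamma)\geq d(D)=2n$. On the other hand, $\Gamma$ is a quotient of $\Lambda\ast\pi_{1}Z$, so (\ref{hlambda}) gives
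\begin{equation*}
h(\Gamma)\leq h(\Lambda)+d(\pi_{1}Z)\leq n+c-\frac{1}{2}.
\end{equation*}
Proposition \ref{converse} shows that $d(\widehat{\Gamma})\leq n+c$. $\square$

\bigskip

It remains to treat surface bundles. Here the rank is supplied by \cite{souto}.

\begin{theorem}[Souto]
\label{souto}If $\psi$ is a pseudo-Anosov homeomorphism of the closed orientable surface of genus $g\geq 2$, then for all large $m$ the fundamental group of the mapping torus of $\psi^{m}$ has rank $2g+1$.
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{fibred}. }Write $\Gamma=\pi\rtimes\langle t\rangle$, where $\pi=\pi_{1}\Sigma$ has standard generators $a_{1},b_{1},\ldots ,a_{g},b_{g}$. We verify the conditions of Lemma \ref{criterion} for $k=2g$.

Let $V$ be a finite simple $\Gamma$-module. The fixed space $V^{\pi}$ is a submodule. If $V^{\pi}=0$, a cocycle is determined by its restriction to $\pi$, since a cocycle vanishing on $\pi$ takes its values in $V^{\pi}$. So $|Z^{1}(\Gamma,V)|\leq |V|^{2g}$. Otherwise $\pi$ acts trivially, and $V$ is a finite field on which $t$ acts as multiplication by some $\lambda$. The restriction of a cocycle to $\pi$ then lies in the $\lambda$-eigenspace of $\phi$ on $\Hom(\pi,V)=V^{2g}$. By hypothesis this eigenspace has dimension at most $2g-1$ over $V$. There are $|V|$ possible values at $t$, and condition a) follows.

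Let $L$ and $N$ be as in condition b) and let $\rho:\Gamma\rightarrow L$ be an epimorphism. Then $\rho(\pi)$ is a normal subgroup of $L$, and it is nontrivial because $L$ is not cyclic. So it contains $N$ and has trivial centralizer. Hence $\rho(t)$ is determined by the restriction of $\rho$ to $\pi$. Now fix $\rho$ modulo $N$. Once the images of $a_{1},b_{1},\ldots ,a_{g}$ are chosen, the surface relation prescribes $\rho(b_{g}a_{g}b_{g}^{-1})$, which leaves at most $|C_{N}(\rho(a_{g}))|$ choices for $\rho(b_{g})$. By (\ref{classes}) there are at most $|N|^{2g-1}\kappa(N)$ surjective lifts. The group $N$ is perfect with trivial centre, so its nontrivial conjugacy classes have at least three elements and $\kappa(N)\leq |N|/2$. This proves b), and so $d(\widehat{\Gamma})\leq 2g$.

Finally, every element of $\mathrm{Sp}_{2g}(\mathbb{Z})$ is induced by a pseudo-Anosov homeomorphism \cite{papa}. Choose such a $\psi$ inducing
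\begin{equation*}
\begin{pmatrix}
0 & -1\\
1 & -1
\end{pmatrix}
\oplus I_{2g-2}.
\end{equation*}
This matrix has order $3$ and is not scalar modulo any prime. Take $\phi=\psi^{m}$ with $m$ large and $m\equiv 1\pmod 3$. Its mapping torus is hyperbolic \cite{thurston}, and $d(\Gamma)=2g+1$ by Theorem \ref{souto}. $\square$

\bigskip

\noindent\textbf{Remark. }The groups in Theorems \ref{cusped} and \ref{closed} have rank $2n+O(1)$ and map onto a free product of $n$ nontrivial finite groups. By \cite{ah} they satisfy $d(\widehat{\Gamma})\geq n$, so in both families $d(\Gamma)/d(\widehat{\Gamma})$ tends to exactly $2$. We do not know whether this ratio is bounded over all hyperbolic $3$-manifolds of finite volume, or even whether their rank is bounded by a function of $d(\widehat{\Gamma})$.

\begin{thebibliography}{99}

\bibitem{ah} M. Ab\'{e}rt and P. Heged\H{u}s, On the number of generators needed for free profinite products of finite groups, arXiv preprint, March 2007.

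\bibitem{agol} I. Agol, Virtual properties of 3-manifolds, in: Proceedings of the International Congress of Mathematicians, Seoul 2014, Vol. I, 141--170.

\bibitem{bw} M. Boileau and S. Wang, Non-zero degree maps and surface bundles over $S^{1}$, J. Differential Geom. 43 (1996), 789--806.

\bibitem{dvl} F. Dalla Volta and A. Lucchini, Finite groups that need more generators than any proper quotient, J. Austral. Math. Soc. Ser. A 64 (1998), 82--91.

\bibitem{dl} E. Detomi and A. Lucchini, Probabilistic generation of finite groups with a unique minimal normal subgroup, J. London Math. Soc. (2) 87 (2013), 689--706.

\bibitem{kms} L. Keen, B. Maskit and C. Series, Geometric finiteness and uniqueness for Kleinian groups with circle packing limit sets, J. Reine Angew. Math. 436 (1993), 209--219.

\bibitem{kovsim} L. G. Kov\'{a}cs and H.-S. Sim, Generating finite soluble groups, Indag. Math. (N.S.) 2 (1991), 229--232.

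\bibitem{li} T. Li, Rank and genus of 3-manifolds, J. Amer. Math. Soc. 26 (2013), 777--829.

\bibitem{lp} M. W. Liebeck and L. Pyber, Upper bounds for the number of conjugacy classes of a finite group, J. Algebra 198 (1997), 538--562.

\bibitem{ls} M. W. Liebeck and G. M. Seitz, Unipotent and Nilpotent Classes in Simple Algebraic Groups and Lie Algebras, Amer. Math. Soc., 2012.

\bibitem{luch} A. Lucchini, On the number of generators of finite images of free products of finite groups, J. Algebra 245 (2001), 552--561.

\bibitem{lm} A. Lucchini and F. Menegazzo, Generators for finite groups with a unique minimal normal subgroup, Rend. Sem. Mat. Univ. Padova 98 (1997), 173--191.

\bibitem{mt} G. Malle and D. Testerman, Linear Algebraic Groups and Finite Groups of Lie Type, Cambridge University Press, 2011.

\bibitem{morgan} J. W. Morgan, On Thurston's uniformization theorem for three-dimensional manifolds, in: The Smith Conjecture, Academic Press, 1984, 37--125.

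\bibitem{myers} R. Myers, Excellent 1-manifolds in compact 3-manifolds, Topology Appl. 49 (1993), 115--127.

\bibitem{noskov} G. A. Noskov, The number of generators of a group, Mat. Zametki 33 (1983), 489--498.

\bibitem{ps} C. Pagano and M. Shusterman, High rank and multiplicity in random and perfect profinite groups, arXiv:2609.30200.

\bibitem{papa} A. Papadopoulos, Diff\'{e}omorphismes pseudo-Anosov et automorphismes symplectiques de l'homologie, Ann. Sci. \'{E}cole Norm. Sup. (4) 15 (1982), 543--546.

\bibitem{souto} J. Souto, The rank of the fundamental group of certain hyperbolic 3-manifolds fibering over the circle, Geom. Topol. Monogr. 14 (2008), 505--518.

\bibitem{thurston} W. P. Thurston, Three-dimensional manifolds, Kleinian groups and hyperbolic geometry, Bull. Amer. Math. Soc. (N.S.) 6 (1982), 357--381.

\bibitem{wise} D. T. Wise, A residually finite version of Rips's construction, Bull. London Math. Soc. 35 (2003), 23--29.

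\end{thebibliography}

\end{document}
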